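# Sampling Spanning Trees and Arborescences with Polylogarithmically Many Laplacian Solves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a random spanning tree can be sampled with nearly-linear work and polylogarithmic depth. We also show that a random arborescence of a directed graph can be sampled in nearly-linear time, up to a factor polylogarithmic in the hitting time of the root. In particular, a random Eulerian tour of a digraph with $m$ arcs can be sampled in time $\widetilde O(m)$, improving on $\widetilde O(m^{3/2})$. These results come from one reduction, from determinantal sampling to polylogarithmically many linear system solves. The reduction applies to determinants the repeated-squaring identity behind the Peng–Spielman solver.

## 1. Introduction

A *random spanning tree* of a connected graph with positive edge weights is a spanning tree $T$ drawn with probability proportional to $\prod_{e\in T}w_e$. In a digraph with root $r$, an *arborescence* picks one out-arc at each vertex other than $r$ so that every vertex reaches $r$. A *random arborescence* is weighted in the same way. We write $n$ and $m$ for the numbers of vertices and edges. Sampling *with error* $\varepsilon\in(0,1/2)$ refers to total variation distance.

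### Previous results

**Spanning trees.** After the random-walk samplers of Aldous, Broder and Wilson [1, 2, 3], a long line of work led to Schild's $m^{1+o(1)}$-time algorithm [4]. Anari, Liu, Oveis Gharan, Vinzant and Vuong [5] then achieved nearly-linear time. These algorithms are sequential.

Polylogarithmic depth was achieved by Teng [6] for unweighted graphs and by Anari, Hu, Saberi and Schild [7] in general. It was extended to determinantal point processes in [8, 9]. These parallel algorithms use dense linear algebra and polynomial work. A recent polylogarithmic-round algorithm for the Broadcast Congested Clique [10] collects sparsified graphs on one machine and samples there. To my knowledge, no algorithm combined polylogarithmic depth with $m^{1+o(1)}$ work, even for unweighted graphs.

**Arborescences and Eulerian tours.** Arborescences can be sampled in matrix multiplication time [11], or by Wilson's algorithm [3], whose cost grows polynomially with hitting times. The lack of an almost-linear time algorithm is pointed out in [7]. For unweighted Eulerian digraphs, random walks give bounds of order $mn$. Anari [12] recently improved this to $\widetilde O(m^{3/2})$ by sampling Eulerian tours directly.

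### New results

**Theorem 1.** Let $G$ be a connected graph with weights in $[1,U]$. A random spanning tree can be sampled with error $\varepsilon$ in work $m\operatorname{polylog}(mU/\varepsilon)$ and depth $\operatorname{polylog}(mU/\varepsilon)$.

**Theorem 2.** Let $G$ be a digraph with arbitrary positive weights and a root $r$. Suppose we are given $\tau$ such that the random walk from any vertex hits $r$ in expected time at most $\tau$. A random arborescence can be sampled with error $\varepsilon$ in time $m\operatorname{polylog}(m\tau/\varepsilon)$.

**Corollary 3.** In a strongly connected Eulerian digraph with weights in $[1,U]$, a random arborescence can be sampled with error $\varepsilon$ in time $m\operatorname{polylog}(mU/\varepsilon)$. In an unweighted one, a uniform Eulerian tour can be sampled with error $\varepsilon$ in time $m\operatorname{polylog}(m/\varepsilon)$.

Theorem 2 is nearly linear whenever $\tau$ is at most quasi-polynomial. The nearly-linear algorithms of [13] for hitting times and stationary distributions have the same kind of dependence. I do not obtain nearly-linear time when $\tau$ is exponential, and Theorem 2 makes no claim about depth.

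Both theorems rest on a general reduction. Write $D_y=\operatorname{diag}(y)$ and $y^S=\prod_{i\in S}y_i$. Let $\circ$ denote the entrywise product and $\|\cdot\|$ the Euclidean or operator norm.

Let $\mu$ be a distribution on subsets of $[m]$, with generating polynomial $g(z)=\sum_S\mu(S)z^S$. For $z\in\mathbb R_{>0}^m$, its *tilt* is $\mu_z(S)=\mu(S)z^S/g(z)$. Call $\mu$ *contractive* if for each such $z$ there is a real matrix $K_z$, not necessarily symmetric, with $\|K_z\|\le1$ and

$$
\mathbb E_{S\sim\mu_z}\prod_{i\in S}(1+y_i)=\frac{g(z\circ(\mathbf 1+y))}{g(z)}=\det(I+K_zD_y)\qquad\text{for all }y. \tag{1}
$$

A *query* of accuracy $\zeta$ to a matrix $K$ returns $Kv$ or $K^\top v$, as requested, with an arbitrary error of norm at most $\zeta\|v\|$.

**Theorem 4.** Let $\ell=\log(m/\varepsilon)$. A contractive distribution can be sampled with error $\varepsilon$ using $O(\ell^6)$ queries to the matrices $K_z$, made in $O(\ell^5)$ rounds. The queries have accuracy $(\varepsilon/m)^{O(1)}$, and their tilts satisfy $|\log z_i|=O(\ell^2)$. The remaining computation has work $m\ell^{O(1)}$ and depth $\ell^{O(1)}$.

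As in the solvers we use [13, 14], we count real arithmetic operations. Square roots, rounding and drawing a standard Gaussian also have unit cost.

### The idea and its sources

Peng and Spielman [14] build their solver on the identity

$$
(I-X)^{-1}=\prod_{j\ge0}\bigl(I+X^{2^j}\bigr),\qquad \|X\|<1,
$$

which can be truncated after very few factors. Taking determinants turns $\det(I-X)$ into the *reciprocal* of a short product of determinants. A reciprocal determinant is a Gaussian integral.

So when $X$ is linear in $y$, a Gaussian density in $y$ multiplied by $\det(I-X)$ is almost exactly the marginal of a pair $(y,\phi)$ in which each half is Gaussian given the other. We prove that alternately resampling the two halves converges in logarithmically many steps, each needing only matrix–vector products. The signs of $y$ are a noisy observation of the random set we want, and polylogarithmically many observations determine that set.

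Representing a determinant by several auxiliary Gaussian fields is Lüscher's multiboson method from lattice field theory [15], here in a non-Hermitian form as in [16]. Sampling through noisy observations is a form of stochastic localization [17, 18], which was applied to parallel determinantal sampling in [8].

The new ingredients are the convergence proof in Section 2 and the construction in Section 5. The latter reduces arborescences to a short chain of contractive distributions. Like the Peng–Spielman chain, it is traversed once down and once up, and its graphs stay sparse.

## 2. Sampling signs from a determinant

Fix $K\in\mathbb R^{m\times m}$ with $\|K\|\le1$. We use two elementary facts:

- The polynomial $\det(I+KD_y)=\sum_S\det(K_{S,S})\,y^S$ is multi-affine.
- If $E$ is real, $m\times m$, and $\|E\|<1$, then $(1-\|E\|)^m\le\det(I+E)\le(1+\|E\|)^m$.

Hence for $0\le\theta<1$,

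$$
\nu_{K,\theta}(s)=2^{-m}\det(I+\theta KD_s)
$$

is a probability distribution on $s\in\{\pm1\}^m$.

Choose $q$ of the form $2^d-1$ with $2^q\ge4m$, and set

$$
\sigma=\frac1{16q},\qquad \theta=\sigma\sqrt{2/\pi}.
$$

**Proposition 5.** One can sample $\nu_{K,\theta}$ with error $O(m^{3/2}q^22^{-q})$ using $O(q^3)$ queries to $K$ of accuracy $2^{-O(q)}$, in $O(q^2)$ rounds. The remaining computation has work $mq^{O(1)}$ and depth $q^{O(1)}$.

### 2.1 The squaring identity for determinants

Let $C_N$ be the $N\times N$ cyclic shift matrix with one nonzero entry negated, so that $\det(I-\lambda C_N)=1+\lambda^N$. Let $\Omega=C_1\oplus C_2\oplus C_4\oplus\dots\oplus C_{2^{d-1}}$, a $q\times q$ signed permutation matrix. Define

$$
H=\Omega\otimes K,\qquad M(y)=I+H(I_q\otimes D_y),\qquad \mathcal B=[-\tfrac12,\tfrac12]^m .
$$

Then $\|H\|\le1$, and a product with $H$ or $H^\top$ costs $q$ simultaneous queries. For $y\in\mathcal B$ we have $\|M(y)\|\le3/2$ and $\|M(y)^{-1}\|\le2$.

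**Lemma 6.** For $y\in\mathcal B$, both $\det(I+KD_y)$ and $\det M(y)$ are positive, and the logarithm of their product has absolute value at most $m2^{-q}$.

*Proof.* Both matrices are within norm $1/2$ of the identity, which gives positivity. Put $X=-KD_y$, so that $M(y)=I-\Omega\otimes X$. Triangularizing $X$ over $\mathbb C$ shows that $\det(I-C_N\otimes X)=\det(I+X^N)$. Therefore

$$
\det(I+KD_y)\det M(y)=\det(I-X)\prod_{j<d}\det\bigl(I+X^{2^j}\bigr)=\det\bigl(I-X^{q+1}\bigr).
$$

The claim follows from $\|X^{q+1}\|\le2^{-q-1}$. ∎

### 2.2 A continuous version of the target

Let $\gamma$ be the density of $N(0,\sigma^2I)$ conditioned on $\mathcal B$. It is a product of symmetric densities. Define two densities on $\mathcal B$:

$$
\rho(y)=\gamma(y)\det(I+KD_y),\qquad \hat\rho(y)\propto\frac{\gamma(y)}{\det M(y)}.
$$

By multi-affinity, $\rho$ integrates to $1$.

**Lemma 7.** Let $y\sim\hat\rho$. The law of $\operatorname{sign}(y)$ is within $3m2^{-q}$ of $\nu_{K,\theta}$. Moreover, for every $t>0$,

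$$
\Pr[\|y\|_\infty>\tfrac14]\le4me^{-8q^2},\qquad \Pr[\min_i|y_i|\le t]\le32mqt. \tag{2}
$$

*Proof.* Lemma 6 gives $|\log(\hat\rho/\rho)|\le2m2^{-q}\le1/2$. So the two densities are within total variation distance $2m2^{-q}$, and $\hat\rho\le2\rho$.

Averaging $\det(I+KD_y)$ over the signs of $y$ gives $1$. Thus $|y_i|$ has the same law under $\rho$ as under $\gamma$. Under $\gamma$, we have $\Pr[|y_i|>1/4]\le2e^{-8q^2}$ and $\Pr[|y_i|\le t]\le t/\sigma$. This proves (2).

Averaging instead over the magnitudes shows that, under $\rho$, the signs have law $\nu_{K,\theta'}$ with $\theta'=\mathbb E_\gamma|y_1|$. Direct integration gives $\theta(1-e^{-32q^2})\le\theta'\le\theta$. By the multi-affine expansion, $\nu_{K,\theta'}$ arises from $\nu_{K,\theta}$ by independently replacing each sign with a uniform one with probability $1-\theta'/\theta$. These two laws are therefore within $me^{-32q^2}\le m2^{-q}$. ∎

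### 2.3 Two Gaussian conditionals

Consider the density on $\mathcal B\times\mathbb R^{qm}$ given by

$$
p(y,\phi)\propto\exp\Bigl(-\frac{\|y\|^2}{2\sigma^2}-\frac{\|M(y)\phi\|^2}{2}\Bigr).
$$

Its $y$-marginal is $\hat\rho$. Given $y$, the vector $M(y)\phi$ is standard Gaussian.

For the other conditional, split $\phi$ into blocks $\phi^1,\dots,\phi^q\in\mathbb R^m$. Let $F(\phi)$ be the $qm\times m$ matrix obtained by stacking $D_{\phi^1},\dots,D_{\phi^q}$. It is linear in $\phi$, and

$$
M(y)\phi=\phi+HF(\phi)y,\qquad \|F(\phi)\|\le\sqrt q\,\|\phi\|_\infty,\qquad F(\phi)^\top\psi=F(\psi)^\top\phi. \tag{3}
$$

Write $J=HF(\phi)$. Given $\phi$, the law of $y$ is a Gaussian $\mathcal N_\phi$ conditioned on $\mathcal B$. This Gaussian has covariance $\sigma^2(I+\sigma^2J^\top J)^{-1}$ and mean $-\sigma^2(I+\sigma^2J^\top J)^{-1}J^\top\phi$.

We sample it by the standard perturbation method [19]. For independent standard Gaussians $\xi\in\mathbb R^m$ and $\eta\in\mathbb R^{qm}$, the vector

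$$
\Psi(\phi)=(I+\sigma^2J^\top J)^{-1}\bigl(\sigma\xi+\sigma^2J^\top(\eta-\phi)\bigr)
$$

has that mean and covariance. By (3), it is the unique solution $u$ of

$$
u=\sigma\xi+\sigma^2F(\phi)^\top H^\top\bigl(\eta-M(u)\phi\bigr). \tag{4}
$$

The conditioning on $\mathcal B$ almost never matters.

**Lemma 8.** Under $p$, we have $\mathbb E\,\mathcal N_\phi(\mathcal B^c)\le12me^{-8q^2}$.

*Proof.* Let $\mathcal B'=[-1/4,1/4]^m$ and $\mathcal S=\mathcal B\setminus\mathcal B'$. Fix $\phi$. The covariance of $\mathcal N_\phi$ is at most $I/16$. So in coordinates in which $\mathcal N_\phi$ is standard, $\mathcal B'$ and $\mathcal B^c$ are at distance at least $1$.

Write the smaller of their two measures as $\Phi(a)$, where $\Phi$ is the normal distribution function and $a\le0$. By Gaussian isoperimetry [20], the open $1$-neighborhood of that set has measure at least $\Phi(a+1)$. Log-concavity of $\Phi$ gives $\Phi(a+1)/\Phi(a)\ge\Phi(1)/\Phi(0)>3/2$. Hence

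$$
\mathcal N_\phi(\mathcal S)\ge\tfrac12\min\{\mathcal N_\phi(\mathcal B'),\ \mathcal N_\phi(\mathcal B^c)\}.
$$

Let $h=\mathcal N_\phi(\mathcal S\mid\mathcal B)$. If $h<1/3$, then $\mathcal N_\phi(\mathcal S)<\frac12\mathcal N_\phi(\mathcal B')$, so $\mathcal N_\phi(\mathcal B^c)\le2\mathcal N_\phi(\mathcal S)\le2h$. Thus $\mathcal N_\phi(\mathcal B^c)\le3h$ in all cases. Finally, $\mathbb Eh=\hat\rho(\mathcal S)$, which is bounded by (2). ∎

### 2.4 Proof of Proposition 5

**Algorithm.** Set $\tilde y_0=0$. For $t=1,\dots,q$, draw independent standard Gaussians $\chi_t,\eta_t\in\mathbb R^{qm}$ and $\xi_t\in\mathbb R^m$. Let $\Psi_t$ be the map $\Psi$ defined by $\xi_t$ and $\eta_t$. Then:

1. Compute $M(\tilde y_{t-1})^{-1}\chi_t$ and clip each entry to $[-4\sqrt q,4\sqrt q]$. Call the result $\tilde\phi_t$.
2. Compute $\Psi_t(\tilde\phi_t)$ and clip each entry to $[-1/2,1/2]$. Call the result $\tilde y_t$.

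Output $\operatorname{sign}(\tilde y_q)$.

**Implementation.** Each step solves a system $(I+E)u=c$ with $\|E\|\le1/2$. In step 2 this holds because $\|F(\tilde\phi_t)\|\le4q$ and $\sigma^2(4q)^2=1/16$.

We iterate $u\leftarrow c-Eu$ from $u=0$. With query accuracy $\zeta\le1/4$, each product $Eu$ has error at most $\zeta\|u\|$. After $j$ iterations the relative error is therefore at most $(3/4)^j+4\zeta$. The right-hand side in step 2 is computed with error at most $\zeta\|\eta_t-\tilde\phi_t\|$.

Suppose all entries of $\chi_t,\xi_t,\eta_t$ are at most $2\sqrt q$ in absolute value. Then all vectors involved have norm $2^{O(q)}$. So $O(q)$ iterations with $\zeta=2^{-O(q)}$ give absolute error at most $\beta:=2^{-q}$ in each step. This gives the stated costs.

**A stationary reference chain.** For the analysis, draw $y_0\sim\hat\rho$ independently. Using the same Gaussians as the algorithm, set

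$$
\phi_t=M(y_{t-1})^{-1}\chi_t,\qquad y_t=\Psi_t(\phi_t).
$$

If $\Psi_t(\phi_t)\notin\mathcal B$, instead draw $y_t$ afresh from $\mathcal N_{\phi_t}(\cdot\mid\mathcal B)$. This is the exact Gibbs sampler for $p$. Both $(y_{t-1},\phi_t)$ and $(y_t,\phi_t)$ therefore have law $p$. In particular, $M(y_t)\phi_t$ is standard Gaussian.

Let $\mathcal E$ be the event that the following hold for every $t\le q$:

- $y_t=\Psi_t(\phi_t)$.
- $\|\phi_t\|_\infty\le4\sqrt q$.
- Each of $\chi_t$, $\xi_t$, $\eta_t$, $H^\top\eta_t$ and $H^\top M(y_t)\phi_t$ has $\ell_\infty$ norm at most $2\sqrt q$.

Given $y_{t-1}$, the entries of $\phi_t$ are centered Gaussians of variance at most $4$. The entries in the third condition are centered Gaussians of variance at most $1$. Lemma 8 and a union bound give $\Pr[\mathcal E^c]=O(mq^2e^{-2q})$.

**Contraction.** Assume $\mathcal E$, and let $\Delta_t=\|\tilde y_t-y_t\|$. Clipping is the projection onto a box that contains the corresponding reference vector, so it cannot increase the distance to that vector.

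For step 1, (3) gives

$$
M(\tilde y_{t-1})^{-1}\chi_t-\phi_t=M(\tilde y_{t-1})^{-1}HF(\phi_t)\,(y_{t-1}-\tilde y_{t-1}).
$$

Since $\|F(\phi_t)\|\le4q$,

$$
\|\tilde\phi_t-\phi_t\|\le8q\Delta_{t-1}+\beta. \tag{5}
$$

For step 2, put $\delta=\tilde\phi_t-\phi_t$, $\tilde J=HF(\tilde\phi_t)$ and $\psi=H^\top(\eta_t-M(y_t)\phi_t)$. Then $\|\psi\|_\infty\le4\sqrt q$. Using (4) for $y_t$ and then (3),

$$
\begin{aligned}
(I+\sigma^2\tilde J^\top\tilde J)\bigl(\Psi_t(\tilde\phi_t)-y_t\bigr)
&=\sigma^2\Bigl[F(\tilde\phi_t)^\top H^\top\bigl(\eta_t-M(y_t)\tilde\phi_t\bigr)-F(\phi_t)^\top\psi\Bigr]\\
&=\sigma^2\Bigl[F(\psi)^\top\delta-F(\tilde\phi_t)^\top H^\top M(y_t)\,\delta\Bigr].
\end{aligned}
$$

The right side has norm at most $\sigma^2(4q+6q)\|\delta\|$. The matrix on the left has an inverse of norm at most $1$. Combining this with (5),

$$
\Delta_t\le10q\sigma^2(8q\Delta_{t-1}+\beta)+\beta\le\tfrac12\Delta_{t-1}+2\beta .
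$$

As $\Delta_0\le\sqrt m$, we obtain $\Delta_q\le5\sqrt m\,2^{-q}$.

So $\tilde y_q$ and $y_q$ have the same signs unless $\mathcal E$ fails or some entry of $y_q$ has absolute value at most $5\sqrt m\,2^{-q}$. Since $y_q\sim\hat\rho$, Lemma 7 bounds the total error by $O(m^{3/2}q^22^{-q})$. ∎

## 3. From signs to sets: proof of Theorem 4

Let $R=\lceil8\theta^{-2}\log(2m/\varepsilon)\rceil$. Start with $z=\mathbf 1$. For $t=1,\dots,R$, sample $s^t\sim\nu_{K_z,\theta}$ and update $z\leftarrow z\circ(\mathbf 1+\theta s^t)$. Output

$$
\hat S=\Bigl\{i:\ \sum_{t}s^t_i>\theta R/2\Bigr\}.
$$

Suppose first that the signs are sampled exactly. Compare with the following experiment. Draw a hidden set $S\sim\mu$. Given $S$, draw all signs $s^t_i$ independently, with mean $\theta$ if $i\in S$ and mean $0$ otherwise.

The likelihood of one sign vector $s$ is $2^{-m}\prod_{i\in S}(1+\theta s_i)$. By Bayes' rule, the law of $S$ given the earlier vectors is $\mu_z$, where $z$ is the algorithm's current tilt. By (1), the next vector then has law $\nu_{K_z,\theta}$. The algorithm and the experiment thus produce identically distributed signs.

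In the experiment, Hoeffding's inequality gives $\Pr[\hat S\ne S]\le me^{-\theta^2R/8}\le\varepsilon/2$.

Now use Proposition 5 in each round. Since $R=O(q^2\ell)$, we can choose $q=\Theta(\ell)$ so that the $R$ sampling errors sum to at most $\varepsilon/2$. Then $R=O(\ell^3)$ and $|\log z_i|\le2\theta R=O(\ell^2)$. The resource bounds follow. ∎

Our queries will be answered by randomized solvers. Their failure probabilities simply add to the error, by comparison with an oracle that replaces each failed answer by the exact one.

## 4. Spanning trees: proof of Theorem 1

Write $\|x\|_L=\sqrt{x^\top Lx}$. An SDDM matrix is a symmetric, positive definite, diagonally dominant matrix with nonpositive off-diagonal entries.

**Fact A** ([14, Theorem 1.2]). Let $L$ be an SDDM matrix with $m$ nonzeros and condition number at most $\kappa$. Given $c$, one can compute, with probability at least $1/2$, a vector $\tilde x$ with $\|\tilde x-L^{-1}c\|_L\le\zeta\|L^{-1}c\|_L$. The work is $m\operatorname{polylog}(m\kappa/\zeta)$ and the depth is $\operatorname{polylog}(m\kappa/\zeta)$.

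To reduce the failure probability to $\delta$, run $O(\log(1/\delta))$ copies in parallel and keep the answer that minimizes $\tilde x^\top L\tilde x-2c^\top\tilde x$.

Let $\mu$ be the spanning tree distribution, and let $B$ be the signed edge–vertex incidence matrix with one column deleted. For a tilt $z$, put $C=D_{w\circ z}^{1/2}B$ and $L=C^\top C$. By the matrix-tree theorem, $g(z)$ is proportional to $\det L$. Hence

$$
\frac{g(z\circ(\mathbf 1+y))}{g(z)}=\det(I+L^{-1}C^\top D_yC)=\det(I+K_zD_y),\qquad K_z=CL^{-1}C^\top .
$$

The matrix $K_z$ is an orthogonal projection, so $\mu$ is contractive.

To answer a query $v$, apply Fact A with $c=C^\top v$ and return $C\tilde x$. The error is

$$
\|C\tilde x-K_zv\|=\|\tilde x-L^{-1}c\|_L\le\zeta\|K_zv\|\le\zeta\|v\|.
$$

The matrix $L$ is SDDM. If the tilted weights lie in $[a,b]$, its eigenvalues lie in $[a/n^2,\,2mb]$. So $\log\kappa=O(\log U+\ell^2)$ for every tilt that is queried, and Theorem 4 completes the proof. ∎

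## 5. Arborescences in dyadic graphs

From now on the vertex set is $V\cup\{r\}$ and $n=|V|$. Loops and parallel arcs are allowed, and arcs leaving $r$ are discarded.

Let $p_e$ be the weight of $e$ divided by the out-weight of its tail. Let $Q$ be the resulting transition matrix restricted to $V$. Give each arborescence $T$ the mass $\omega_G(T)=\prod_{e\in T}p_e$. This is proportional to the desired distribution, because $T$ has exactly one arc out of each vertex of $V$. Tutte's matrix-tree theorem [21] states that

$$
Z(G):=\sum_T\omega_G(T)=\det(I-Q).
$$

Call $G$ *dyadic of level $k$* if:

- every weight belongs to $\{1,2,4,\dots,2^k\}$;
- every $v\in V$ has out-weight exactly $2^k$ and in-weight at most $2^k$;
- every vertex can reach $r$.

**Proposition 9.** A random arborescence of a dyadic graph of level $k\geq1$ with $m$ arcs can be sampled with error $\varepsilon$ in time $m\cdot\operatorname{poly}(k,\log(m/\varepsilon))$.

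We will lower the level by one without adding any arcs.

### 5.1 The directed solver

An *Eulerian Laplacian* is a square matrix with nonpositive off-diagonal entries whose row and column sums are all zero.

**Fact B** ([13, Corollary 1.2]). Let $L$ be the Eulerian Laplacian of a strongly connected graph, with $m$ nonzeros, and let $c\perp\mathbf 1$. With high probability, one can compute $\tilde x$ with $\|\tilde x-L^+c\|_L\le\zeta\|L^+c\|_L$ in time $m\operatorname{polylog}(m/\zeta)$.

**Lemma 10.** Let $N$ have $m$ nonzeros, nonpositive off-diagonal entries, and nonnegative row and column sums. Suppose $\|N\|,\|N^{-1}\|\le\kappa$. Then $N^{-1}c$ can be computed to within $\zeta\|c\|$, with probability $1-\delta$, in time $m\operatorname{polylog}(m\kappa/(\zeta\delta))$.

*Proof.* Let $N'=N+\lambda I$ with $\lambda=\zeta/(4\kappa^2)$. This changes the inverse by at most $\zeta/2$ in norm. Add one row and one column to $N'$ so that all row and column sums vanish. The result is a strongly connected Eulerian Laplacian $L$.

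Given $x$, let $u$ be obtained by subtracting the last entry of $x$ from its other entries. Then $Lx=(N'u,-\mathbf 1^\top N'u)$. Also $\|x\|_L^2=u^\top N'u$ lies between $\lambda\|u\|^2$ and $(\kappa+\lambda)\|u\|^2$. So Fact B, with right-hand side $(c,-\mathbf 1^\top c)$ and accuracy $(\zeta/\kappa)^{O(1)}$, suffices. Repeat it and keep the answer of smallest residual. ∎

### 5.2 Contracting and splitting

Let $G$ be dyadic of level $k$.

**Contracting.** An arc $u\to v$ of weight $2^k$ is the only out-arc of $u$, so it lies in every arborescence. Record this arc, delete it and $u$, and redirect the arcs entering $u$ to $v$. This gives a weight-preserving correspondence between arborescences.

If $v\ne r$, the deleted arc was the only in-arc of $v$. So the graph remains dyadic of level $k$. The arcs of weight $2^k$ form paths that can meet only at $r$, and all of them can be contracted in linear time.

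If $V$ becomes empty, we are done. This always happens when $k=0$. Otherwise, all weights are now at most $2^{k-1}$.

**Splitting.** Partition the out-arcs of each $v\in V$ into sets $\mathrm{Out}_v^0,\mathrm{Out}_v^1$, each of weight exactly $2^{k-1}$. Partition its in-arcs into sets $\mathrm{In}_v^0,\mathrm{In}_v^1$, each of weight at most $2^{k-1}$. To find these partitions, sort the weights in decreasing order. Each partial sum is a multiple of the next weight, so the partial sums cannot jump over $2^{k-1}$.

For $s\in\{0,1\}^V$, form $G_s$ by replacing each $v$ with two vertices $v^0,v^1$:

- the arcs of $\mathrm{In}_v^j$ enter $v^j$;
- the arcs of $\mathrm{Out}_v^j$ leave $v^{j\oplus s_v}$.

The graph $G_s$ has the same arcs and weights as $G$. If $Z(G_s)>0$, it is dyadic of level $k-1$.

**Lemma 11.** We have $Z(G)=2^{-n}\sum_sZ(G_s)$. Suppose $s$ is drawn with probability proportional to $Z(G_s)$, and $T'$ is a random arborescence of $G_s$. Then $(s,T')$ can be converted into a random arborescence of $G$ in time $O(n\log(2n))$.

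*Proof.* First split just one vertex $v$, obtaining two graphs $G^0$ and $G^1$. An arborescence of either has the form $\mathcal F\cup\{e_0,e_1\}$, where $e_j\in\mathrm{Out}_v^j$ and $\mathcal F$ is a forest with roots $r,v^0,v^1$. These forests are the same for $G^0$ and $G^1$. As arc sets, they are exactly the spanning forests of $G$ with roots $r$ and $v$.

Call an out-arc of $v$ *safe* if its head reaches $r$ in $\mathcal F$. The arborescences of $G$ are exactly the sets $\mathcal F\cup\{e\}$ with $e$ safe.

Fix $\mathcal F,e_0,e_1$. The number of graphs among $G^0,G^1$ in which $\mathcal F\cup\{e_0,e_1\}$ is an arborescence equals the number of safe arcs among $e_0,e_1$. This is clear if both or neither are safe. If exactly one is safe, the other leads to some $v^i$. It must then leave $v^{1-i}$, which happens in exactly one of the two graphs.

*Merge* $v^0$ and $v^1$ by keeping a uniformly random safe arc among $e_0,e_1$. Apply this rule to the measure $\frac12(\omega_{G^0}+\omega_{G^1})$. In the split graphs, $e_j$ has transition probability $2p_{e_j}$. So for safe $e_0$, the mass sent to $\mathcal F\cup\{e_0\}$ is

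$$
\sum_{e_1\in\mathrm{Out}_v^1}\tfrac12(2p_{e_0})(2p_{e_1})\prod_{e\in\mathcal F}p_e=p_{e_0}\prod_{e\in\mathcal F}p_e .
$$

The same holds with the indices exchanged. The image measure is therefore $\omega_G$.

Splitting one vertex does not change the sets of in-arcs and out-arcs of any other vertex. Merging the vertices one at a time thus maps $2^{-n}\sum_s\omega_{G_s}$ to $\omega_G$. This proves the identity and the correctness of the conversion.

For the running time, store the current arborescence in a link-cut tree [22]. To merge, cut $v^0$ and $v^1$ from their parents, and find the roots of those parents. Link $v^0$ and $v^1$ to a new node, and link that node to the chosen parent. Each of these operations takes logarithmic amortized time. ∎

### 5.3 The splitting distribution is contractive

Identify $s\in\{0,1\}^V$ with a subset of $V$, and let $\mu(s)\propto Z(G_s)$.

**Lemma 12.** The distribution $\mu$ is contractive. If $|\log z_v|\le b$ for all $v$, a query to $K_z$ can be answered with probability $1-\delta$ in time $m\cdot\operatorname{poly}(k,b,\log(m/(\zeta\delta)))$.

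*Proof.* Let $W$ be the $2n\times2n$ transition matrix of $G_{\mathbf 0}$ on its non-root vertices. Its row and column sums are at most $1$, so $\|W\|\le1$. Let $A$ be the $2n\times n$ matrix whose column $v$ is $\mathbf e_{v^0}-\mathbf e_{v^1}$. Then $A^\top A=2I$. Define

$$
P(x)=I-AD_xA^\top,\qquad N(x)=I-P(x)W,\qquad f(x)=\det N(x).
$$

For $x\in[0,1]^V$, the matrix $P(x)$ swaps $v^0$ and $v^1$ with probability $x_v$. In particular, $P(s)W$ is the transition matrix of $G_s$, so $f(s)=Z(G_s)$.

Each $x_v$ multiplies a matrix of rank at most one in $N(x)$, so $f$ is multi-affine. Hence $f>0$ on $(0,1)^V$, and

$$
g(z)\propto f(x)\prod_v(1+z_v),\qquad\text{where }x_v=\frac{z_v}{1+z_v}.
$$

*The kernel.* Fix $z$ and the corresponding $x$. Put

$$
\Sigma=\operatorname{diag}\bigl(\sqrt{x_v(1-x_v)}\bigr),\qquad \Gamma=A^\top WN(x)^{-1}A,\qquad K_z=D_x+\Sigma\Gamma\Sigma .
$$

Replacing $z_v$ by $z_v(1+y_v)$ multiplies $1+z_v$ by $1+x_vy_v$. It changes $x$ to $x'$, where

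$$
D_{x'-x}=\Sigma^2D_y(I+D_xD_y)^{-1}.
$$

Since $N(x')=N(x)+AD_{x'-x}A^\top W$, we have $f(x')/f(x)=\det(I+\Gamma D_{x'-x})$. For small $y$ this gives

$$
\frac{g(z\circ(\mathbf 1+y))}{g(z)}=\det\bigl(I+(D_x+\Gamma\Sigma^2)D_y\bigr)=\det(I+K_zD_y),
$$

where the last step conjugates by $\Sigma$. Both sides are polynomials in $y$, so (1) holds.

*The norm.* Given $c\in\mathbb R^V$, put

$$
u=N(x)^{-1}A\Sigma c,\qquad t=A^\top Wu,\qquad a=\Sigma c-D_xt .
$$

Then $K_zc=D_xc+\Sigma t$ and $u=Wu+Aa$. Consequently,

$$
\begin{aligned}
0\le\tfrac12\bigl(\|u\|^2-\|Wu\|^2\bigr)&=\langle a,\,t+a\rangle\\
&=\sum_v\Bigl[\Sigma_{vv}^2(c_v^2-t_v^2)+(1-2x_v)\Sigma_{vv}c_vt_v\Bigr]\\
&=\langle K_zc,\ c-K_zc\rangle .
\end{aligned}
$$

Thus $\|K_zc\|^2\le\langle K_zc,c\rangle$, which implies $\|K_z\|\le1$.

*Queries.* A query needs one solve in $N(x)$ or its transpose, plus $O(m)$ operations. The matrix $\bar Q=P(x)W$ is nonnegative, has $O(m)$ nonzeros, and has row and column sums at most $1$. So $\|N(x)\|\le2$, and Lemma 10 applies once we bound $\|N(x)^{-1}\|$.

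In the chain $\bar Q$, each out-arc of $v$ is taken from either copy of $v$ with probability at least $p_*=2^{-k}e^{-b}$. Every state therefore has a path to $r$ of at most $n$ transitions, each of probability at least $p_*$. For any vector $u$, the bound on the column sums gives

$$
u^\top N(x)u\ \ge\ \tfrac12\sum_{i,j}\bar Q_{ij}(u_i-u_j)^2+\tfrac12\sum_i\Bigl(1-\sum_j\bar Q_{ij}\Bigr)u_i^2\ \ge\ \frac{p_*}{2n}\|u\|_\infty^2 .
$$

The second inequality is Cauchy–Schwarz along the path from a state maximizing $|u_i|$, with value $0$ at $r$. Hence $\|N(x)^{-1}\|\le4n^2/p_*$. ∎

**Proof of Proposition 9.** Contract, and then sample $s$ using Theorem 4 and Lemma 12, with error $\varepsilon/k$ including solver failures. If some vertex of $G_s$ cannot reach $r$, stop with an arbitrary output. This has probability zero under exact sampling. Otherwise recurse on $G_s$, convert the result by Lemma 11, and restore the contracted arcs.

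There are at most $k$ sampling stages, so the total error is at most $\varepsilon$. Every graph in the recursion has at most $m$ arcs, and hence at most $m$ non-root vertices. The time bound follows. ∎

## 6. General digraphs

It remains to make an arbitrary digraph dyadic. The first step is a rescaling, following Cohen et al. [23].

**Lemma 13.** Under the hypothesis of Theorem 2, one can find $h$ with $(I-Q^\top)h\in[1/2,3/2]^V$, with probability $1-\delta$, in time $m\operatorname{polylog}(m\tau/\delta)$. Any such $h$ has entries in $[1/2,\,2n\tau]$.

*Proof.* For $0\le\alpha\le2n$, let $L_\alpha=(1+\alpha)I-Q^\top$. Its inverse $\sum_{j\ge0}(1+\alpha)^{-j-1}(Q^\top)^j$ is nonnegative. The row sums of $\sum_jQ^j$ are the expected hitting times of $r$. Hence

$$
\|L_\alpha^{-1}\|_{1\to1}\le\min(1/\alpha,\tau).
$$

Call $h$ *$\alpha$-good* if $L_\alpha h\in[1/2,3/2]^V$. Such a vector has entries in $[1/(2+2\alpha),\,2n\tau]$. Moreover, $L_\alpha D_h$ has nonnegative row and column sums, and both it and its inverse have norm $\operatorname{poly}(n\tau)$. So an $\alpha$-good vector lets us apply $L_\alpha^{-1}$ by Lemma 10.

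The vector $\mathbf 1/(1+2n)$ is $2n$-good. Given an $\alpha$-good vector, set $\alpha'=0$ if $\alpha\le1/(2\tau)$, and $\alpha'=\alpha/2$ otherwise. The map

$$
u\mapsto L_\alpha^{-1}\bigl(\mathbf 1+(\alpha-\alpha')u\bigr)
$$

contracts $\ell_1$ distances by a factor of $1/2$, and its fixed point is $L_{\alpha'}^{-1}\mathbf 1$. So $O(\log(2n\tau))$ iterations, each with inverse-polynomial accuracy, produce an $\alpha'$-good vector. We reach $\alpha=0$ after $O(\log(2n\tau))$ stages. ∎

**Proof of Theorem 2.** Find $h$ by Lemma 13 with $\delta=\varepsilon/4$. Put $\Lambda=8mn\tau/\varepsilon$, and give each arc $e$ with tail $u$ the integer weight $w'_e=\lceil\Lambda h_up_e\rceil$.

Each $v\in V$ now has out-weight at least $\Lambda h_v$. Its in-weight is at most

$$
\Lambda(Q^\top h)_v+m\le\Lambda h_v-\Lambda/2+m\le\Lambda h_v .
$$

The rounding changes the distribution of the next arc at any vertex by at most $m/(\Lambda h_v)\le2m/\Lambda$ in total variation. Wilson's algorithm [3] samples an arborescence exactly from at most $n$ random walks, each stopped no later than its arrival at $r$. With the original weights it takes at most $n\tau$ steps in expectation. Couple its runs under the two sets of weights step by step. This shows that the two arborescence distributions are within $n\tau\cdot2m/\Lambda=\varepsilon/4$.

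Choose $k=O(\log(m\tau/\varepsilon))$ so that $2^k$ exceeds every out-weight. Add a loop at each $v\in V$ to bring its out-weight to $2^k$. Its in-weight is then at most $2^k$, and loops occur in no arborescence.

Finally, replace each arc by parallel arcs according to the binary expansion of its weight. The result is dyadic of level $k$ and has $O(mk)$ arcs. Identifying parallel copies maps its random arborescence to a random arborescence for $w'$. Apply Proposition 9 with error $\varepsilon/2$. ∎

**Proof of Corollary 3.** In an Eulerian digraph of total weight $w(E)$, the expected return time to $u$ is $w(E)$ divided by the out-weight of $u$. So for each arc $e=(u,v)$, the expected hitting time of $u$ from $v$ is at most $w(E)/w_e\le mU$. Summing backwards along a directed path from $r$ gives $\tau\le nmU$, and Theorem 2 applies.

For tours, fix a first arc out of $r$. By the BEST theorem [24], tours correspond bijectively to pairs consisting of an arborescence and an ordering of the remaining out-arcs at each vertex. The arborescence specifies the last exit from each vertex other than $r$. The number of orderings does not depend on the arborescence. So sample the arborescence, choose the orderings uniformly, and trace the tour in $O(m)$ steps. ∎

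## References

1. D. Aldous. The random walk construction of uniform spanning trees and uniform labelled trees. *SIAM J. Discrete Math.*, 1990.
2. A. Broder. Generating random spanning trees. FOCS 1989.
3. D. B. Wilson. Generating random spanning trees more quickly than the cover time. STOC 1996.
4. A. Schild. An almost-linear time algorithm for uniform random spanning tree generation. STOC 2018.
5. N. Anari, K. Liu, S. Oveis Gharan, C. Vinzant, T.-D. Vuong. Log-concave polynomials IV: approximate exchange, tight mixing times, and near-optimal sampling of forests. STOC 2021.
6. S.-H. Teng. Independent sets versus perfect matchings. *Theoret. Comput. Sci.*, 1995.
7. N. Anari, N. Hu, A. Saberi, A. Schild. Sampling arborescences in parallel. ITCS 2021. arXiv:2012.09502.
8. N. Anari, Y. Huang, T. Liu, T.-D. Vuong, B. Xu, K. Yu. Parallel discrete sampling via continuous walks. STOC 2023.
9. N. Anari, S. Chewi, T.-D. Vuong. Fast parallel sampling under isoperimetry. COLT 2024.
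10. *Fast spanning tree sampling in Broadcast Congested Clique.* arXiv:2603.25018, 2026.
11. C. Colbourn, W. Myrvold, E. Neufeld. Two algorithms for unranking arborescences. *J. Algorithms*, 1996.
12. N. Anari. Sampling directed Eulerian tours in $\widetilde O(m^{3/2})$ time. arXiv:2605.29566, 2026.
13. M. B. Cohen, J. Kelner, R. Kyng, J. Peebles, R. Peng, A. B. Rao, A. Sidford. Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations. FOCS 2018. arXiv:1811.10722.
14. R. Peng, D. A. Spielman. An efficient parallel solver for SDD linear systems. STOC 2014.
15. M. Lüscher. A new approach to the problem of dynamical quarks in numerical simulations of lattice QCD. *Nucl. Phys. B*, 1994.
16. A. Boriçi, Ph. de Forcrand. Systematic errors of Lüscher's fermion method and its extensions. *Nucl. Phys. B*, 1995.
17. R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.*, 2013.
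18. A. El Alaoui, A. Montanari. An information-theoretic view of stochastic localization. *IEEE Trans. Inform. Theory*, 2022.
19. G. Papandreou, A. Yuille. Gaussian sampling by local perturbations. NIPS 2010.
20. C. Borell. The Brunn–Minkowski inequality in Gauss space. *Invent. Math.*, 1975.
21. W. T. Tutte. The dissection of equilateral triangles into equilateral triangles. *Proc. Cambridge Philos. Soc.*, 1948.
22. D. Sleator, R. Tarjan. A data structure for dynamic trees. *J. Comput. System Sci.*, 1983.
23. M. B. Cohen, J. Kelner, J. Peebles, R. Peng, A. Sidford, A. Vladu. Faster algorithms for computing the stationary distribution, simulating random walks, and more. FOCS 2016.
24. T. van Aardenne-Ehrenfest, N. G. de Bruijn. Circuits and trees in oriented linear graphs. *Simon Stevin*, 1951.
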